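\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\lw}{{\textstyle\bigwedge}}
\renewcommand{\phi}{\varphi}
\renewcommand{\emptyset}{\varnothing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\init}{init}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
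\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\title[$\Delta$-algebras of bounded rank]{$\Delta$-algebras of bounded rank:\\ Secant varieties of Segre varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In characteristic zero, we prove that the coordinate ring of tensors of bounded rank, with arbitrarily many factors, is a noetherian algebra in Snowden's category of $\Delta$-modules. It follows that the ideal of the $r$-th secant variety of any Segre variety is generated in degrees bounded by a function of $r$ alone. This is the ideal-theoretic form of a theorem of Draisma--Kuttler. We obtain the same uniformity for the syzygies of every fixed order.
\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}
Equivariant commutative algebra proves uniform statements about an infinite family of rings by assembling the family into one object with many symmetries. Ganapathy's study of the infinite exterior algebra \cite{gan1} displays the usual pattern. A Gr\"obner argument gives noetherianity, a shift functor relates the torsion modules to the rest, and bounds on syzygies follow. For several of the families that motivated the subject, the first step is missing: noetherianity is known for closed subsets \cite{dk14,de15,dra19}, but not for ideals.

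The basic example is the family of tensors of bounded rank. Let $\sigma_r(V_1,\ldots,V_n)$ be the Zariski closure of the set of sums of $r$ pure tensors in $(V_1\otimes\cdots\otimes V_n)^*$. It is the cone over the $r$-th secant variety of a Segre variety. Draisma--Kuttler \cite{dk14} proved that it is cut out \emph{as a set} by equations whose degree is bounded in terms of $r$, and left open the same question for its ideal. Sam \cite{sam1,sam2} answered the corresponding question for symmetric tensors, and Laudone \cite{lau18} for alternating tensors. We answer the original question.

We work over an algebraically closed field $k$ of characteristic zero.

\begin{theorem}\label{thm:syz}
For all $r$ and $p$ there is an integer $d(r,p)$ such that, for every $n$ and all finite dimensional vector spaces $V_1,\ldots,V_n$, the graded vector space
\[
\Tor_p^{\Sym(V_1\otimes\cdots\otimes V_n)}\bigl(k[\sigma_r(V_1,\ldots,V_n)],\,k\bigr)
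\]
vanishes in degrees $>d(r,p)$. In particular, the ideal of $\sigma_r(V_1,\ldots,V_n)$ is generated in degrees $\le d(r,1)$.
\end{theorem}

For fixed $n$, independence of the dimensions of the $V_i$ is well known \cite{lm04}. The content of the theorem is independence of $n$. As far as we know, this was open for the ideal when $r\ge3$, and for the higher syzygies when $r\ge 2$.

One can apply linear maps to the factors of a tensor, permute the factors, and merge several factors into one. Snowden's $\Delta$-modules \cite{sno13} are the functors that record these operations, and the rings $A=\Sym(V_1\otimes\cdots\otimes V_n)$ form an algebra in this category. Let $\fd_{r+1}\subset A$ be the ideal generated by the $(r+1)\times(r+1)$ minors of all flattenings. Theorem~\ref{thm:syz} follows quickly from our structural result.

\begin{theorem}[Noetherianity Theorem]\label{thm:main}
Every finitely generated module over the $\Delta$-algebra $A/\fd_{r+1}$ is noetherian.
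\end{theorem}

\begin{remark}
Snowden \cite{sno13} showed that the $p$-th syzygies of $\sigma_r$ of any one fixed degree form a finitely generated $\Delta$-module. For $r=1$ only finitely many degrees occur, which gave his finiteness theorem for syzygies of Segre varieties. Theorem~\ref{thm:main} extends that theorem to all $r$.
\end{remark}

The main new tool is a descent theorem (Theorem~\ref{thm:descent}). Suppose that $R\subset B$ are algebras which agree away from a closed subvariety $Y$. Roughly, the theorem says that $R$ is noetherian if $B$ and $k[Y]$ are, even though $B$ need not be finite over $R$. The proof makes the obstruction to descending a submodule into a finitely generated $B$-module, and then shows that this module is killed by a power of $B_+$.

To apply it, we show that outside a degenerate locus, a tensor whose flattenings have rank at most $r$ comes from the multiplication in a commutative algebra of dimension $r$. If this algebra is not local, the tensor is canonically a sum of tensors of smaller rank, and we take $B$ to be the ring of symmetric functions of the summands. If it is local, we build $B$ from a monomial algebra that records the tangent directions. Gr\"obner degeneration is needed only for this monomial algebra.

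\subsection{Additional results}
\begin{itemize}
\item We prove a Nullstellensatz whose exponent does not depend on the number of factors (Proposition~\ref{prop:null}).
\item Theorem~\ref{thm:syz} holds for every $\Delta$-variety of bounded flattening rank, such as a secant variety of the tangential variety. Moreover, its $p$-th syzygies are generated by finitely many of them under the three operations above (Corollary~\ref{cor:variety}).
\item The ideal of the general Markov model on a tree is generated in degrees bounded in terms of the number of states (Remark~\ref{rmk:trees}).
\end{itemize}
Our proof gives no explicit value of $d(r,p)$. Characteristic zero is used throughout, notably for Schur functors and for the exactness of invariants.

\subsection{Relation to other work}
Table~\ref{tab:other} lists the closest earlier bounds that are independent of the order of the tensor.

\begin{table}[ht]
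\begin{tabular}{|l|l|l|}
\hline
Variety & What is bounded & Reference\\
\hline
Segre & all syzygies & \cite{sno13}\\
$\sigma_2$ of Segre--Veronese & ideal & \cite{rai12}\\
tangential of Segre--Veronese & ideal & \cite{or14}\\
$\sigma_r$ of Segre & set-theoretic equations & \cite{dk14}\\
$\sigma_r$ of Veronese & all syzygies & \cite{sam1,sam2}\\
$\sigma_r$ of Grassmannian & all syzygies & \cite{lau18}\\
\hline
\end{tabular}
\medskip
\caption{Earlier uniform degree bounds}\label{tab:other}
\end{table}

\subsubsection{Gr\"obner methods}
Proposition~\ref{prop:grobner} follows the strategy of Sam--Snowden \cite{ss17}. Draisma--Oosterhof \cite{do18} proved a related noetherianity theorem for products of varieties of rank one tensors. As in \cite{gan1}, we also use Cohen's theorem.

\subsubsection{Tensors and commutative algebras}
The idea of working inside the flattening variety and inverting a minor that involves few factors is due to Draisma--Kuttler \cite{dk14}, and Lemma~\ref{lem:contract} is a version of their contraction lemma. The commuting matrices of Section~\ref{ss:structure} go back to Strassen \cite{str83}; see also \cite{lm17}.

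\subsubsection{$\GL$-algebras}
Theorem~\ref{thm:main} is an analogue, for an unbounded number of factors, of Snowden's theorem that finitely generated bounded twisted commutative algebras are noetherian \cite{sno13}. It does not address the noetherianity of unbounded $\GL$-algebras, which fails in positive characteristic \cite{gan2,gan3}.

\subsection{Outline}
Section~\ref{s:bg} contains definitions. Section~\ref{s:basic} treats the monomial algebras and torsion modules. The descent theorem is proved in Section~\ref{s:descent}, Theorem~\ref{thm:main} in Section~\ref{s:main}, and Theorem~\ref{thm:syz} in Section~\ref{s:syz}.

\subsection{Notation}
\begin{description}[align=right,labelwidth=2cm,leftmargin=!]
\item[$\bV$] a family $(V_i)_{i\in S}$ of finite dimensional vector spaces, with $S$ finite
\item[$V_L$] the tensor product of the $V_i$ with $i\in L\subset S$; thus $V_\emptyset=k$
\item[$A$] the algebra $\bV\mapsto\Sym(V_S)$
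\item[$\fd_t$] the ideal of $t\times t$ minors of all flattenings
\item[$X_r$] the reduced zero locus of $\fd_{r+1}$
\item[{$[s]$}] the set $\{1,\ldots,s\}$
\item[$R_+$] the ideal of positive degree elements of $R$
\end{description}

\section{Background}\label{s:bg}
\subsection{$\Delta$-modules}
A \emph{morphism} from $(V_i)_{i\in S}$ to $(V'_j)_{j\in S'}$ consists of a surjection $f\colon S'\to S$ and linear maps $V_i\to V'_{f^{-1}(i)}$. A \emph{$\Delta$-module} is a functor from nonempty families to vector spaces. A map $\pi$ defined on $S$ gives a \emph{merged family} $\bV_\pi$, whose members are the spaces $V_L$ for the nonempty fibers $L$ of $\pi$. There is a canonical morphism $\bV_\pi\to\bV$.

\subsubsection*{Small modules}
For $d\ge0$ and a finite set $\Lambda$, put $\cT_{d,\Lambda}(\bV)=V_S^{\otimes d}\otimes k[\Lambda^S]$, where morphisms act on $\Lambda^S$ by precomposition. We write $\cT$ for any such module. A $\Delta$-module is \emph{small} if it is a subquotient of a finite direct sum of these. Tensor products of small modules are small.

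A $\Delta$-module that is polynomial of degree $d$ in each $V_i$ and generated by finitely many elements is small. Indeed, the submodule generated by an element at $(U_a)_{a\in\Lambda}$ is a quotient of
\[
\bV\mapsto\bigoplus_{f\colon S\twoheadrightarrow\Lambda}\ \bigotimes_{a\in\Lambda}\Div^d\Hom(U_a,V_{f^{-1}(a)}),
\]
which embeds in a finite sum of copies of $\cT_{d,\Lambda}$.

\subsubsection*{Bounded modules}
On families with a fixed index set, each functor we consider is a direct sum of tensor products of Schur functors in the $V_i$. It is \emph{bounded} if there is a $\rho$, independent of the index set, such that all the partitions that occur have at most $\rho$ rows. A subquotient of a bounded functor vanishes if it vanishes when all $V_i=k^n$, for a single $n\ge\rho$. We use this frequently.

\subsection{$\Delta$-algebras}
In this paper a \emph{$\Delta$-algebra} is a bounded functor $R$ from nonempty families to graded commutative algebras such that $R_0=k$ and each $R_d$ is small and of degree $d$ in every $V_i$. Tensor products are taken pointwise. An $R$-module is \emph{finitely generated} if it is a quotient of $R\otimes E$ with $E$ small. We use the same term for $A$, which satisfies all these conditions except boundedness.

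\subsubsection*{Shifts and colors}
A \emph{frame} is a pair $(\bW,\Gamma)$ consisting of a family $\bW$, possibly empty, and a finite set $\Gamma$ of colors. Let $M$ be an $R$-module. A \emph{$(\bW,\Gamma)$-submodule} $N$ of $M$ assigns to each family $\bV$ with a coloring $\kappa\colon S\to\Gamma$ an $R(\bW\sqcup\bV)$-submodule
\[
N(\bV,\kappa)\subset M(\bW\sqcup\bV).
\]
These must be compatible with the color-preserving morphisms $\bV\to\bV'$, which act as the identity on $\bW$. We allow $\bV$ to be empty when $\bW$ is not. We call the members of $\bW$ \emph{frozen}.

\subsubsection*{Noetherianity}
We call $M$ \emph{noetherian} if, for every frame, its $(\bW,\Gamma)$-submodules satisfy the ascending chain condition. Ordinary submodules correspond to empty $\bW$ and one color. We call $R$ \emph{noetherian} if every $R\otimes\cT$ is a noetherian $R$-module. In that case all finitely generated $R$-modules are noetherian, $R$ is generated in bounded degree, and each $R(\bV)$ is a finitely generated $k$-algebra.

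We use the following form of Cohen's theorem \cite{coh67}; see \cite{hs12,nr19}.

\begin{theorem}\label{thm:cohen}
Let $P$ be a finitely generated $k$-algebra, fix $c$, and put $P_J=P[x_{i,j}: i\in J,\ j\in[c]]$ for each finite set $J$. Suppose the ideals $I_J\subset P_J$ are compatible with all injections of finite sets. Then there is a $b$ such that every $I_J$ is generated by the images of the $I_{J'}$ with $J'\subset J$ and $|J'|\le b$.
\end{theorem}

\subsection{Flattenings}
A \emph{tensor} is an element $T\in V_S^*$, so $A(\bV)$ is the ring of polynomial functions on tensors. The \emph{flattening} of $T$ at $L\subset S$ is the bilinear form that it defines on $V_L\times V_{S\setminus L}$. We allow $L=\emptyset$, so $X_0=\{0\}$. By the Cauchy formula, $A/\fd_{r+1}$ is bounded. A \emph{$\Delta$-variety} is a collection of reduced closed cones $Y(\bV)\subset V_S^*$ preserved by pullback along morphisms. Examples are $\sigma_r\subset X_r$.

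\begin{lemma}\label{lem:contract}
Let $E\subset V_L^*$ have dimension $r\ge1$. There is a subset $K\subset L$ with $|K|\le r-1$ such that contraction with general vectors $v_i\in V_i$, for $i\in L\setminus K$, maps $E$ injectively to $V_K^*$.
\end{lemma}
\begin{proof}
For $K=\emptyset$ the general kernel has dimension $r-1$. Suppose that adding any one index $i$ to $K$ leaves the dimension of the general kernel unchanged. Then the kernel for $K$ equals the kernel for $K\cup\{i\}$, which does not depend on $v_i$. So the general kernel is constant. Its elements are killed by all the contractions, so it is zero. Thus we can add indices, each lowering the dimension, until the kernel vanishes.
\end{proof}

Applying the lemma to both sides of a flattening gives the following.

\begin{corollary}\label{cor:pair}
If some flattening of $T$ has rank $r\ge1$, then there are disjoint $K_1,K_2\subset S$ of size $\le r-1$ such that contracting $T$ with general vectors in the other factors gives a form of rank $r$ on $V_{K_1}\times V_{K_2}$.
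\end{corollary}

\section{Basic results on $\Delta$-algebras}\label{s:basic}
\subsection{Tangent algebras}
Fix $e,r\ge0$. Consider polynomial functions of a symmetric $e$-linear form $\vartheta$ on $k^r$ and of
\[
q_i\in(\Sym^2V_i)^*,\qquad u_i\in\Hom(\lw^2V_i,k^r)\qquad(i\in S).
\]
Let $\widetilde D_{2d}(\bV)$ be the span of the monomials that have degree $d$ in $\vartheta$, degree $d$ in $(q_i,u_i)$ for each $i$, and total degree $ed$ in the $u_i$. To a merged factor $V_L$ we attach the pair
\[
q_L=\bigotimes_{i\in L}q_i,\qquad u_L=\sum_{i\in L}u_i\otimes\bigotimes_{j\in L\setminus\{i\}}q_j .
\]
This makes $\widetilde D=\bigoplus_d\widetilde D_{2d}$ a functor to algebras. It preserves the locus where
\[
q_i(vv')=\xi_i(v)\xi_i(v'),\qquad u_i(v\wedge v')=\xi_i(v)\eta_i(v')-\xi_i(v')\eta_i(v)
\]
for some $\xi_i\in V_i^*$ and $\eta_i\in\Hom(V_i,k^r)$. The \emph{tangent algebra} $D_{e,r}$ is the quotient of $\widetilde D$ obtained by restricting functions to this locus. It is bounded, with $\rho=r+1$, and $\GL_r$ acts on it.

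\begin{lemma}\label{lem:pullback}
If $f\in\widetilde D(\bV)$ involves $u_i$ only for $i\in K$, and $\pi$ is injective on $K$, then $f$ is in the image of $\widetilde D(\bV_\pi)$.
\end{lemma}
\begin{proof}
Squares span $\Sym^2V_i$. So on a fiber $L$ of $\pi$ it suffices to obtain the functions $\prod_{j\in L}q_j(v_j^2)$ and $u_i(v\wedge v')\prod_{j\ne i}q_j(v_j^2)$. The first is $q_L(w^2)$ for $w=\bigotimes_{j\in L}v_j$. The second is $u_L((v\otimes w)\wedge(v'\otimes w))$ for $w=\bigotimes_{j\ne i}v_j$.
\end{proof}

A monomial of degree $2d$ involves at most $ed$ of the $u_i$. Hence $\widetilde D_{2d}$ is generated by finitely many elements, and $D_{e,r}$ is a $\Delta$-algebra.

\begin{proposition}\label{prop:grobner}
Every finite tensor product of tangent algebras, including $k$, is noetherian.
\end{proposition}
\begin{proof}
Index the tensor factors by a finite set $G$. Fix a frame and a module $\cT$. By boundedness, it suffices to prove the chain condition for $\bigotimes_{g\in G}\widetilde D^{(g)}\otimes\cT$ on the families with all $V_i=k^n$, for a fixed $n$.

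\emph{Monomials.} A basis monomial $\mu$ consists of a \emph{head}, which contains the variables $\vartheta_g$ and everything at the frozen factors, and a \emph{column} $\mu_i$ for each $i\in S$. A column is a monomial in the coordinates of the $q_g$ and $u_g$, multiplied by one of finitely many basis symbols coming from $\cT$. Let $d_g$ be the common degree of the columns in $(q_g,u_g)$. Order heads by a monomial order, and columns by a monomial order that first compares the total degree in the $u_g$. Given a total order on $S$, order monomials lexicographically, starting with the head. Write $\init(N)$ for the set of leading monomials of a submodule $N$, over all ordered colored sets $S$.

We show that every infinite sequence of monomials has a term $\mu$ and a later term $\mu'$ such that
\begin{equation}\label{eq:implies}
\mu\in\init(N)\ \Longrightarrow\ \mu'\in\init(N)\qquad\text{for every submodule }N.
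\end{equation}
This rules out a strictly increasing chain $N_1\subsetneq N_2\subsetneq\cdots$, by choosing the $t$-th monomial in $\init(N_{t+1})\setminus\init(N_t)$.

\emph{Choice of $\mu$ and $\mu'$.} Passing to a subsequence, write $G=G_0\sqcup G_1$, where $d_g$ is constant for $g\in G_0$ and tends to infinity for $g\in G_1$. Call a column \emph{ordinary} if it involves no $u_g$ with $g\in G_0$, and has degree $\le d_g/2$ in $u_g$ for each $g\in G_1$. The total degree in $u_g$ is a fixed multiple of $d_g$, so the number of other columns is bounded. The \emph{type} of an ordinary column consists of its color, its $G_0$-part and its basis symbol. There are finitely many types. Flag the non-ordinary columns and the first ordinary column of each type. We may assume that the number of flagged columns is constant.

By Dickson's lemma and Higman's lemma \cite{hig52}, we may further assume the following, for the first term $\mu$ (on $S$) and every later term $\mu'$ (on $S'$). The head of $\mu$ divides that of $\mu'$, and there is an increasing injection $j\colon S\to S'$, preserving colors, flags, ordinariness and types, such that $\mu_i$ divides $\mu'_{j(i)}$. Divisibility includes equality of the basis symbols.

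The map $j$ is bijective on flagged columns. Define $f\colon S'\to S$ by $f(j(i))=i$, and by sending each $i'\notin j(S)$ to the first column of $\mu$ with the same type as $\mu'_{i'}$. Then $f$ preserves colors, and $j(i)$ is the first element of $f^{-1}(i)$.

\emph{New columns.} Let $\nu$ be a column, and let $v=(v_1,\ldots,v_n)$ be a tuple of vectors in $k^n$. Define $\psi_v(\nu)$ by substituting $v_a$ for each basis vector $e_a$ in the basis symbol, and $q_g(v_av_b)$ for both $q_g(e_ae_b)$ and each coordinate of $u_g(e_a\wedge e_b)$. Write $\psi_v(\nu)=\psi^1_v\psi^0_v$, where $\psi_v^1$ is the part in $P=k[q_g:g\in G_1]$. Let $F$ be the span of all the $\psi_v^0$.

At a point where all $q_g\neq0$, the function $\psi^1_v$ is nonzero for general $v$. So the $\psi_v(\nu)$ generate $P\otimes F$ at that point. By the Nullstellensatz, they generate it in every multidegree whose entries are all sufficiently large. Suppose now that $\nu$ is ordinary. Taking $v_a=e_a$ shows that $F$ contains the $G_0$-part of $\nu$ times its basis symbol. For $i'\notin j(S)$, the column $\mu'_{i'}$ has degree $\ge d'_g/2$ in $q_g$ for $g\in G_1$. Hence, if $\mu'$ is late enough in the sequence, we can write
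\begin{equation}\label{eq:column}
\mu'_{i'}=\sum_{v}c_{i',v}\,\psi_v(\mu_{f(i')})\qquad(i'\notin j(S)).
\end{equation}
Here the sum is finite, and $c_{i',v}$ has degree $d'_g-d_g$ in $(q_g,u_g)$ and the same degree in $u_g$ as $\mu'_{i'}$.

\emph{Proof of \eqref{eq:implies}.} Let $x\in N$ have leading monomial $\mu$. Choose a tuple $v(i')$ from \eqref{eq:column} for each $i'\notin j(S)$. Apply to $x$ the morphism over $f$ that sends $e_a\in V_i$ to $e_a$ in position $j(i)$, tensored with $v(i')_a$ in the other positions $i'\in f^{-1}(i)$. Then multiply by the quotient of the heads, by $\mu'_{j(i)}/\mu_i$ in column $j(i)$, and by $c_{i',v(i')}$ in column $i'$. The degrees show that this multiplier lies in $\bigotimes_g\widetilde D^{(g)}$. Summing over all choices gives an element $x'\in N$.

The operator $x\mapsto x'$ is a tensor product of operators, one on the head and one for each $i\in S$. The $i$-th operator sends a column $\nu$ to terms whose column $j(i)$ is $\nu\mu'_{j(i)}/\mu_i$, plus terms whose column $j(i)$ is smaller because a variable $u$ has moved out of it. For $\nu=\mu_i$, the terms of the first kind add up to $\bigotimes_{i'\in f^{-1}(i)}\mu'_{i'}$ by \eqref{eq:column}.

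Consider a term of $x'$ arising from a monomial $\nu\le\mu$ with the same head as $\mu$. Let $i$ be the first index at which $\nu_i\neq\mu_i$ or a variable $u$ has moved. All positions before $j(i)$ lie in fibers of earlier indices. So the term agrees with $\mu'$ before $j(i)$, and is smaller at $j(i)$. If there is no such $i$, the term is $\mu'$. Monomials with smaller heads give smaller terms. Thus $x'$ has leading monomial $\mu'$.
\end{proof}

In particular, small modules are generated by finitely many elements.

\subsection{Stably noetherian algebras}
A \emph{test algebra} is a $\Delta$-algebra $C$ such that $C\otimes D$ is noetherian for every finite tensor product $D$ of tangent algebras. An $R$-module $M$ is \emph{stably noetherian} if $M\otimes C\otimes\cT$ is a noetherian $R\otimes C$-module for every test algebra $C$ and every $\cT$. This property passes to subquotients and extensions. We call $R$ stably noetherian if it is so as a module over itself.

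\begin{lemma}\label{lem:closure}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Tangent algebras are stably noetherian, and stably noetherian algebras are noetherian.
\item Quotients and tensor products of stably noetherian algebras are stably noetherian. So are their invariants under a reductive group.
\item Let $\fa\subset R$ be a finitely generated ideal with $R/\fa$ stably noetherian. Then every finitely generated $R$-module killed by a power of $\fa$ is stably noetherian.
\item Let $B$ be generated by $\Delta$-subalgebras $R$ and $R'$, and let $H\subset R_d\cap R'_d$ be a $\Delta$-submodule, with $d>0$. If $R'$ and $R/(H)$ are stably noetherian, then so is $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first claim holds by definition. For the second, $k$ is a test algebra by Proposition~\ref{prop:grobner}.

(b) Quotients are clear. If $C$ is a test algebra, then so is each $C\otimes D$. Hence $R\otimes C$ is a test algebra when $R$ is stably noetherian, which gives the claim for tensor products. For invariants under $G$, a submodule $N$ of $R^G\otimes C\otimes\cT$ is recovered from $RN$ as $(RN)^G$.

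(c) The $\fa$-adic filtration is finite, and its quotients are finitely generated $R/\fa$-modules.

(d) Filter $B$ by the subspaces $R_{\le t}R'$. The associated graded algebra is a quotient of $R\otimes R'$. The space $H\otimes 1$ maps to zero in it, since $H$ lies in filtration $0$. So $\gr B$ is a quotient of $R/(H)\otimes R'$. Finally, nested submodules of $B\otimes C\otimes\cT$ with the same associated graded module are equal.
\end{proof}

\begin{lemma}\label{lem:koszul}
Let $R=A/I$ be a noetherian $\Delta$-algebra, and let $M$ be a finitely generated $R$-module. Then $\Tor_p^A(M,k)$ is generated, as a $\Delta$-module, by finitely many elements. In particular, $I$ is a finitely generated ideal of $A$.
\end{lemma}
\begin{proof}
The Koszul complex exhibits $\Tor_p^A(M,k)$ as a subquotient of the finitely generated $R$-module $M\otimes\lw^p(A_1)$, and it is killed by $R_+$. For the last claim, use $I/A_+I=\Tor_1^A(R,k)$.
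\end{proof}

\subsection{Torsion modules}\label{ss:torsion}
Let $\fa$ be an ideal. A module $Q$ is \emph{$\fa$-torsion} if each value of $Q$ is killed by some power of the corresponding value of $\fa$. The exponent may depend on the family, and our goal is to remove this dependence. For a map $\pi$ on the index set of $\bV$, let $\fa_\pi\subset\fa(\bV)$ be the ideal generated by the image of $\fa(\bV_\pi)$.

\begin{lemma}\label{lem:blocks}
Let $R$ be a $\Delta$-algebra and fix a frame. Let $Q$ be a subquotient, in this frame, of a finitely generated $R$-module. Assume that $Q$ is generated by finitely many elements and is $\fa$-torsion. Then for each $s$ there is an $N$ such that $\fa_\pi^N$ kills $Q$ on every family $\bW\sqcup\bV$, for every map $\pi$ from its index set to $[s]$.
\end{lemma}
\begin{proof}
Suppose the generators live on families with at most $b$ unfrozen factors. By boundedness, a single power $\fa^N$ kills $Q$ on all families with at most $bs$ unfrozen factors. Let $x$ be the image of a generator under a morphism over $f\colon S\to S_0$. Both $x$ and the generators of $\fa_\pi$ come from $\bW\sqcup\bV_{(f,\pi)}$, which has at most $bs$ unfrozen factors. So $\fa_\pi^Nx=0$.
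\end{proof}

We combine this with two counting facts.
\begin{enumerate}[label=(C\arabic*)]
\item If $|K|\le t$ and $s\ge t^2$, then at least half of the maps $S\to[s]$ are injective on $K$.
\item If each of $2N$ conditions holds for at least half of the maps $S\to[s]$, then some map satisfies $N$ of them.
\end{enumerate}

Call a $\Delta$-algebra $B$ \emph{spread} if, for all large $s$, every ideal $B_+(\bV)$ is generated by elements each of which lies in $(B_+)_\pi$ for at least half of the maps $\pi\colon S\to[s]$. In that case (C2) gives
\begin{equation}\label{eq:spread}
B_+^{2N}\subset\sum_\pi (B_+)_\pi^N .
\end{equation}

\begin{lemma}\label{lem:spread}
The algebras $D_{e,r}^{\GL_r}$ are spread, as is every $\Delta$-algebra that is a quotient of $(A^{\otimes m})^{\fS_m}$. Quotients and tensor products of spread algebras are spread.
\end{lemma}
\begin{proof}
The algebra $D_{e,r}^{\GL_r}$ is noetherian. So it is generated by elements of bounded degree that are homogeneous in each $u_i$, and each of these involves boundedly many $u_i$. Apply Lemma~\ref{lem:pullback}, (C1), and the exactness of invariants. Next, $A(\bV_\pi)\to A(\bV)$ is an isomorphism for every $\pi$, so the same holds for $(A^{\otimes m})^{\fS_m}$. The last claim is clear.
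\end{proof}

For an ideal of $A$, we carry out this argument locally, and only up to lower order terms.

\begin{proposition}[Uniform Nullstellensatz]\label{prop:null}
Let $\fa\subset A$ be a finitely generated homogeneous ideal containing $\fd_{r+1}$. Let $Q$ be a finitely generated module over a $\Delta$-algebra that is a quotient of $A$. If $Q$ is $\fa$-torsion, then $\fa^NQ=0$ for some $N$.
\end{proposition}
\begin{proof}
We induct on $r$. If $r=0$, then $\fa$ is $A_+$ or $A$. So $\fa=\fa_\pi$ for constant $\pi$, and Lemma~\ref{lem:blocks} applies.

Let $r\ge1$. By boundedness we may take all $V_i=k^n$, with basis $e_0,\ldots,e_{n-1}$, for one large $n$. It suffices to find an $N$ such that $\fa^{2N}Q$ vanishes locally at every point of $X_r\setminus X_{r-1}$. Indeed, $\fa^{2N}Q$ is then finitely generated and $(\fa+\fd_r)$-torsion, so the induction hypothesis applies to it.

Let $T$ be such a point. The coordinates $x_w$ of $A(\bV)$ are indexed by words $w$ on $S$. Take $K_1,K_2$ as in Corollary~\ref{cor:pair} and put $K=K_1\cup K_2$. After a change of bases, there are words $\alpha_1,\ldots,\alpha_r$ on $K_1$ and $\beta_1,\ldots,\beta_r$ on $K_2$ such that $\delta=\det(x_{\alpha_a\beta_b})$ is nonzero at $T$. Here and below, unspecified letters are $0$. Let $\|w\|$ be the number of nonzero letters of $w$ outside $K$, and let $P\subset A(\bV)$ be the subring generated by the $x_w$ with $\|w\|\le1$.

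Suppose $\|w\|\ge2$. Call a partition $S=L_1\sqcup L_2$ \emph{admissible for $w$} if $K_j\subset L_j$ and $w$ has a nonzero letter in $L_j\setminus K$, for $j=1,2$. Take the minor of the flattening at $L_1$ with rows $\alpha_1,\ldots,\alpha_r,w|_{L_1}$ and columns $\beta_1,\ldots,\beta_r,w|_{L_2}$. It lies in $\fa$, and has the form
\begin{equation}\label{eq:minor}
\delta x_w+(\text{a polynomial in the $x_{w'}$ with $\|w'\|<\|w\|$}).
\end{equation}
Fix one such minor $g_w$ for each $w$. Then $A(\bV)[\delta^{-1}]$ is a polynomial ring over $P[\delta^{-1}]$ in the $g_w$. So $\fa[\delta^{-1}]$ is generated by the $g_w$ and by $\fa\cap P$. By \eqref{eq:minor}, the minor for another admissible partition differs from $g_w$ by an element of the ideal generated by $\fa\cap P$ and the $g_{w'}$ with $\|w'\|<\|w\|$.

Padding words with the letter $0$ is induced by a morphism of families. So Theorem~\ref{thm:cohen}, with $J=S\setminus K$, shows that $\fa\cap P$ is generated by elements obtained by padding from subsets of $S$ of size at most $b$. As $|K|\le 2r$, we can take $b$ independent of $S$ and $T$. Give these generators height $0$, and give $g_w$ height $\|w\|$.

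A generator of height $0$ lies in $\fa_\pi$ whenever $\pi$ is injective on the corresponding subset. For $g_w$, choose two nonzero letters of $w$ outside $K$, in positions $i_1,i_2$. If $\pi$ is injective on $K\cup\{i_1,i_2\}$, then some admissible partition consists of unions of fibers of $\pi$, and its minor lies in $\fa_\pi$. Take $s=(b+2r)^2$. By (C1), for at least half of the maps $\pi\colon S\to[s]$, a given generator is congruent to an element of $\fa_\pi$ modulo generators of smaller height.

Let $N$ be given by Lemma~\ref{lem:blocks} for this $s$. By (C2), a product of $2N$ generators lies in some $\fa_\pi^N$, modulo products of $2N$ generators of smaller total height. Induction on the total height gives $\fa^{2N}\subset\sum_\pi\fa_\pi^N$ after inverting $\delta$. So $\fa^{2N}Q$ vanishes locally at $T$.
\end{proof}

\begin{corollary}\label{cor:torsion}
Let $Y\subset X_r$ be a $\Delta$-variety with $k[Y]$ stably noetherian, and let $R$ be a $\Delta$-algebra that is a quotient of $A$. Every finitely generated $I(Y)$-torsion $R$-module is killed by a power of $I(Y)$, and is stably noetherian.
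\end{corollary}
\begin{proof}
The ideal $I(Y)$ is finitely generated by Lemma~\ref{lem:koszul}. Apply Proposition~\ref{prop:null} and Lemma~\ref{lem:closure}(c).
\end{proof}

\section{The Descent Theorem}\label{s:descent}

\begin{theorem}[Descent Theorem]\label{thm:descent}
Let $R\subset B$ be $\Delta$-algebras, with $R$ a quotient of $A$, and let $Y\subset X_r$ be a $\Delta$-variety. Assume that:
\begin{enumerate}[label=(\alph*)]
\item $B$ is stably noetherian and spread;
\item $k[Y]$ is stably noetherian;
\item each element of each $B(\bV)/R(\bV)$ is killed by a power of $I(Y)(\bV)$.
\end{enumerate}
Then $R$ is stably noetherian.
\end{theorem}
\begin{proof}
Filter $B$ by $F^t=R\cdot B_{\le t}$, so that $F^0=R$. By Corollary~\ref{cor:torsion}, each $F^t/F^0$ is a stably noetherian $R$-module killed by a power of $I(Y)$. The algebra $\gr B$ is a quotient of $R\otimes B$, with $B_t$ mapping to $\gr^tB$. Its ideal $\gr^+B=\bigoplus_{t>0}\gr^tB$ is generated by the images of finitely many $B_t$. So $\gr^+B$ is also killed by a power of $I(Y)$. By Lemma~\ref{lem:closure}(b) and (c), it is a stably noetherian $R\otimes B$-module.

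Fix a test algebra $C$, a module $\cT$ and a frame. All submodules below are taken in this frame. Put $\Psi=B\otimes C\otimes\cT$ and $\Psi^t=F^t\otimes C\otimes\cT$. We must prove the chain condition for $\Psi^0$. It is enough to prove the following claim.
\begin{equation}\label{eq:claim}
\text{If $N\subset\Psi^0$ has finitely many generators, then $(BN\cap\Psi^0)/N$ is noetherian.}
\end{equation}
Indeed, let $N_1\subset N_2\subset\cdots$ be a chain in $\Psi^0$. As $\Psi$ is noetherian, some $N_a$ contains a submodule $N$ with finitely many generators such that $BN=\bigcup_bBN_b$. From then on the chain lies between $N$ and $BN\cap\Psi^0$.

Choose a small $\Delta$-submodule of $\Psi^0$ that contains the generators of $N$, and let $E$ be its intersection with $N$. Put $\Phi=B\otimes C\otimes E$ and $\Phi^t=F^t\otimes C\otimes E$. Multiplication gives a filtered $B\otimes C$-linear map $\partial\colon\Phi\to\Psi$ with image $BN$. Both $\gr^+\Phi$ and $\gr^+\Psi$ satisfy the chain condition over $R'=R\otimes B\otimes C$. Set
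\[
J_t=\partial(\Phi^t)\cap\Psi^0 .
\]
Then $J_0=N$ and $\bigcup_tJ_t=BN\cap\Psi^0$. The module $J_t/N$ is a subquotient of $\Phi^t/\Phi^0$, so it is noetherian. It remains to show that the chain $(J_t)$ stabilizes.

\emph{Step 1: lifting modulo $\Psi^0$.} For $b\ge0$, let $L_b\subset\gr^+\Psi$ be the $R'$-submodule whose degree $t$ part is the image of $\partial(\Phi^{t+b})\cap\Psi^t$. These submodules increase with $b$. Fix a $b$ from which they are constant. Removing leading terms one at a time gives
\begin{equation}\label{eq:lift}
\partial(\Phi)\cap\Psi^t\subset\partial(\Phi^{t+b})+\Psi^0\qquad\text{for all }t\geq 0.
\end{equation}

\emph{Step 2: an action of $B$.} Let $Z^t=\{x\in\Phi^t:\partial x\in\Psi^0\}$. Let $\overline Z\subset\bigoplus_{t>b}\gr^t\Phi$ be the sum of the images of the $Z^t$. We claim that $\overline Z$ is an $R'$-submodule. It is clearly stable under $R\otimes C$. Take $x\in Z^t$ with $t>b$, and $c\in B_d$. Then $\partial(cx)\in\Psi^d$. By \eqref{eq:lift}, there is an $x'\in\Phi^{d+b}$ with $cx-x'\in Z^{t+d}$. Since $d+b<t+d$, the elements $cx-x'$ and $cx$ have the same image in $\gr^{t+d}\Phi$. This proves the claim.

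Let $\overline Z_0\subset\overline Z$ be the $R'$-submodule formed by the images of the spaces $\ker\partial\cap\Phi^t$. The surjection $\partial\colon Z^t\to J_t/J_{t-1}$ has kernel $Z^{t-1}+(\ker\partial\cap\Phi^t)$. Therefore
\[
Q=\bigoplus_{t>b}J_t/J_{t-1}\cong\overline Z/\overline Z_0
\]
is an $R'$-module on which $B_d$ raises $t$ by $d$. It has finitely many generators, being a subquotient of $\gr^+\Phi$.

\emph{Step 3: nilpotence.} On a fixed colored family, the $J_t$ are submodules of a finitely generated module over a finitely generated $k$-algebra. So they stabilize there, by the Hilbert basis theorem. This means that $Q$ is $B_+$-torsion. By Lemma~\ref{lem:blocks} and \eqref{eq:spread}, a single power of $B_+$ kills $Q$. Now $Q$ has finitely many generators, $B$ is generated in bounded degree, and $R\otimes C$ preserves $t$. Hence $J_t=J_{t-1}$ for all large $t$. This proves \eqref{eq:claim}.
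\end{proof}

\section{The Noetherianity Theorem}\label{s:main}
We prove by induction on $r$ that $k[X_r]$ is stably noetherian. This is clear for $k[X_0]=k$. In this section, we fix $r\ge1$ and assume that $k[X_{r-1}]$ is stably noetherian.

\subsection{The degenerate locus}
A \emph{witness} for $T\in X_r(\bV)$ is a pair of disjoint subsets $L,L'\subset S$ such that, for some $x\in V_{S\setminus(L\cup L')}$, the form $T(-\otimes-\otimes x)$ on $V_L\times V_{L'}$ has rank $r$. The element $x$ need not be pure. The flattening at $L$ then has rank $r$. By Lemma~\ref{lem:contract}, any witness can be shrunk to one with $|L|,|L'|\le r-1$.

For $K\subset S$, let $Z_K\subset X_r(\bV)$ be the closed cone of tensors that have no witness disjoint from $K$. A morphism over $f\colon S'\to S$ pulls $Z_{K'}$ back into $Z_{f(K')}$, because the preimage under $f$ of a witness is a witness. So, with $m=2r(2r+1)$,
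\[
Z=\bigcup_{|K|\le m}Z_K
\]
is a $\Delta$-variety.

\begin{proposition}\label{prop:degenerate}
The algebra $k[Z]$ is stably noetherian.
\end{proposition}
\begin{proof}
Let $E=C\otimes\cT$, with $C$ a test algebra. For a family $\bU$ and a tuple $\iota=(\iota_1,\ldots,\iota_j)$ of its indices, with $j\le m$, put
\[
M_\iota(\bU)=\bigoplus_{\iota_{j+1},\ldots,\iota_m}k[Z_{\{\iota_1,\ldots,\iota_m\}}(\bU)]\otimes E(\bU).
\]
The sum runs over all tuples of indices of $\bU$. If the entries of $\iota$ are frozen in a frame $(\bW,\Gamma)$, then $M_\iota(\bW\sqcup-)$ is an $A\otimes C$-module in that frame: the component of a pullback at a tuple is the pullback of the component at its image. We prove the chain condition for it, in all such frames, by descending induction on $j$. This suffices, since $k[Z]\otimes E$ embeds in the module with $j=0$.

Let $j=m$, and let $K$ be the set of entries of $\iota$. We may assume $V_K\neq0$. Choose a basis $x_1,\ldots,x_c$ of $V_K$ and a nonzero pure tensor $\zeta\in V_K^*$. The injective linear map
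\[
T\longmapsto\bigl(\zeta\otimes T(x_t\otimes-)\bigr)_{t\in[c]}
\]
sends $Z_K$ into $(X_{r-1})^c$. It commutes with the morphisms of the frame, because $K$ is frozen. So $M_\iota$ is a quotient of the noetherian module $k[X_{r-1}]^{\otimes c}\otimes E$, and $k[X_{r-1}]^{\otimes c}$ acts on it through $k[Z_K]$.

Let $j<m$. Then $M_\iota$ is the direct sum of the finitely many modules $M_{(\iota,i)}$ with $i$ frozen, and of $M'=\bigoplus_{i\in S}M_{(\iota,i)}$. It remains to treat $M'$. By boundedness, we may test equality of its submodules on families with all $V_i=k^n$.

Enlarge the frame by a frozen factor $k^n$ with index $*$, and by a second coloring $\epsilon\colon S\to\{0,1\}$. Given a submodule $N\subset M'$ and a color $\gamma\in\Gamma$, consider the elements of $N$ on the family $k^n\sqcup\bV$, with $*$ colored $\gamma$, whose components vanish at all $i\in S$ with $\epsilon(i)=0$. Their components at $*$ form a submodule $N^\gamma\subset M_{(\iota,*)}$ in the enlarged frame.

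Suppose $N_1\subset N_2$ and $N_1^\gamma=N_2^\gamma$ for all $\gamma$. Let $x\in N_2$ be nonzero. Take $*$ to be an index in the support of $x$, and $\epsilon$ to be the indicator function of the rest of the support. We find an element of $N_1$ that has the same component at $*$ and whose support is contained in that of $x$. Induction on the size of the support gives $x\in N_1$. So the chain condition for $M_{(\iota,*)}$ implies the one for $M'$.
\end{proof}

\subsection{Tensors outside the degenerate locus}\label{ss:structure}
Given $T$ and vectors $1_i\in V_i$, we write $\langle x\rangle=T(x\otimes\bigotimes_{i\notin L}1_i)$ for $x\in V_L$. Juxtaposition denotes the tensor product of elements on disjoint sets of factors.

\begin{lemma}\label{lem:commute}
Let $T\in X_r$. Suppose that $\langle xx'\rangle$ has rank $r$ on $V_{K_1}\times V_{K_2}$, and let $E$ be the quotient of $V_{K_1}$ by the left kernel. For $L$ disjoint from $K_1\cup K_2$ and $y\in V_L$, there is a unique endomorphism $\phi(y)$ of $E$ with $\langle xyx'\rangle=\langle(\phi(y)x)x'\rangle$. Moreover, $\phi(yy')=\phi(y')\phi(y)$ when $y$ and $y'$ lie on disjoint sets.
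\end{lemma}
\begin{proof}
The flattening at $K_1\cup L$ has rank at most $r$, and contains the given form of rank $r$. So each of its rows equals a row coming from $V_{K_1}$, and a row that vanishes on $V_{K_2}$ vanishes identically. This gives $\phi(y)$, and shows that $xy$ and $\phi(y)x$ have the same row. Evaluating this row on $y'x'$ gives the last claim.
\end{proof}

Let $\Sigma$ be the reduced affine variety of pairs $(\cA,\ell)$, where $\cA$ is a commutative unital algebra structure on $k^r$ and $\ell\in\cA^*$. Put $\cP(\bV)=\Sigma\times\prod_{i\in S}\Hom(V_i,k^r)$. A point $(\cA,\ell,(a_i))$ gives linear maps $a\colon V_L\to\cA$, defined by $a(\bigotimes v_i)=\prod a_i(v_i)$. These make $\cP$ contravariant in $\bV$. We have a natural map
\[
\tau\colon\cP\to X_r,\qquad \tau(\cA,\ell,(a_i))=\ell\circ a .
\]
Two points of $\cP$ are \emph{equivalent} if they differ by an element of $\GL_r$ and a substitution
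\begin{equation}\label{eq:units}
a_i\mapsto\gamma_ia_i,\qquad \ell\mapsto\ell\bigl({\textstyle\prod_i}\gamma_i^{-1}\cdot-\bigr),\qquad\gamma_i\in\cA^\times .
\end{equation}
Equivalent points have the same image under $\tau$.

\begin{proposition}\label{prop:structure}
Let $T\in X_r\setminus Z$.
\begin{enumerate}[label=(\alph*)]
\item We have $T=\tau(\cA,\ell,(a_i))$ for a point with the following properties. The form $\ell(\alpha\beta)$ on $\cA$ is nondegenerate; there are $1_i\in V_i$ with $a_i(1_i)=1$; and there are disjoint sets $L_1,\ldots,L_{2r+1}$ with $a(V_{L_b})=\cA$.
\item The fiber $\tau^{-1}(T)$ is a single equivalence class, and $\tau$ has a regular section on a neighborhood of $T$ in $X_r$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Some flattening of $T$ has rank $r$. Choose $K_1,K_2$, and vectors $1_i$ for $i\notin K=K_1\cup K_2$, as in Corollary~\ref{cor:pair}. Let $\phi$ be given by Lemma~\ref{lem:commute}. Since $T\notin Z$, we can successively choose $2r+1$ witnesses $(L_b,L_b')$, with parts of size $\le r-1$, that are disjoint from $K$ and from each other.

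Let $L$ be disjoint from $K$. By Lemma~\ref{lem:commute}, the row of $y\in V_L$ in the flattening at $L$ determines $\phi(y)$ and is determined by it. So this flattening has rank $\dim\phi(V_L)$. Hence $\cA=\phi(V_{S\setminus K})$ has dimension at most $r$, while its subspaces $\phi(V_{L_b})$ have dimension $r$. Thus they all equal $\cA$. Applying the product rule to $L_1$ and $L_2$ shows that $\cA$ is a commutative unital algebra. Put $a_i=\phi|_{V_i}$ for $i\notin K$.

For $z\in V_K$, there is a functional $\ell_z\in\cA^*$ with $T(zy)=\ell_z(\phi(y))$ for all $y\in V_{S\setminus K}$. The rank $r$ form attached to the witness $(L_1,L_1')$ is therefore $\ell(\phi(y)\phi(y'))$, for a functional of the shape
\[
\ell=\sum_t\ell_{z_t}(\gamma_t\cdot-),\qquad z_t\in V_K,\ \gamma_t\in\cA .
\]
So $\ell$ is nondegenerate, and $\ell_z=\ell(a(z)\cdot-)$ for a linear map $a\colon V_K\to\cA$. We have $\sum_ta(z_t)\gamma_t=1$, so no character of $\cA$ kills $a(V_K)$. There are finitely many characters, so $a(\bigotimes_{i\in K}1_i)$ is a unit for general vectors $1_i$. Rescaling $\ell$ by this unit, we may assume that it equals $1$.

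The form $\langle yy'\rangle=\ell(\phi(y)\phi(y'))$ now has rank $r$ on $V_{L_1}\times V_{L_2}$. Apply Lemma~\ref{lem:commute} to this pair. The space $E$ is $\cA$, and $z\in V_K$ acts on it by multiplication by $a(z)$. The product rule shows that $a(\bigotimes_{i\in K}v_i)=\prod_{i\in K}a_i(v_i)$, for linear maps $a_i$ with $a_i(1_i)=1$. This proves (a).

(b) For $b=1,2,3$, choose $x_{b,1},\ldots,x_{b,r}\in V_{L_b}$ that map to a basis of $\cA$. Let $U\subset X_r\setminus Z$ be the open set where the matrices $(\langle x_{b,s}x_{b',t}\rangle)_{s,t}$ are invertible for all $b\ne b'$. It contains $T$. Consider any point of $\cP$ over $U$. For this point,
\[
\langle x_{b,s}x_{b',t}\rangle=\ell\Bigl(a(x_{b,s})\,a(x_{b',t})\prod_{i\notin L_b\cup L_{b'}}a_i(1_i)\Bigr).
\]
So the $a(x_{b,s})$ form a basis for each $b$, and the displayed product of the $a_i(1_i)$ is a unit. Every $i$ lies outside two of the three sets, so every $a_i(1_i)$ is a unit. The point is therefore equivalent to a \emph{normalized} one, in which $a_i(1_i)=1$ and the $a(x_{1,s})$ are the standard basis of $k^r$.

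A normalized point is determined by its image in $U$, through regular formulas. Indeed, let $b\in\{2,3\}$, and let $y$ lie on a set disjoint from $L_b$. Cramer's rule recovers $a(y)$ from the numbers $\langle yx_{b,t}\rangle=\ell(a(y)a(x_{b,t}))$. This gives every $a_i$, the unit element, the basis $a(x_{3,t})$, and the products $a(x_{1,s})a(x_{3,t})=a(x_{1,s}x_{3,t})$. Hence it gives the multiplication. Finally, $\ell(a(x_{1,s}))=\langle x_{1,s}\rangle$. Every point of $U$ has a preimage by (a), so these formulas define a section over $U$.
\end{proof}

\subsection{A stratification}
Call a subset of $\Sigma$ \emph{invariant} if it is stable under $\GL_r$ and under multiplication of $\ell$ by units. For a closed invariant subset $\Sigma'$, let $X(\Sigma')$ be the union of $Z$ with the image under $\tau$ of the part of $\cP$ over $\Sigma'$. It is closed by Proposition~\ref{prop:structure}(b), so it is a $\Delta$-variety.

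Let $\Sigma'\subset\Sigma''$ be closed and invariant. Let $\cP^\circ$ be the part of $\cP$ over $\Sigma''\setminus\Sigma'$, with its reduced structure, and let $R$ be the image of $\tau^*\colon A\to k[\cP^\circ]$. The variety $X(\Sigma'')$ is the union of $X(\Sigma')$ and the closure of $\tau(\cP^\circ)$. So we have an inclusion of $A$-modules
\begin{equation}\label{eq:union}
k[X(\Sigma'')]\subset k[X(\Sigma')]\oplus R .
\end{equation}

\begin{lemma}\label{lem:birational}
If $f\in k[\cP^\circ(\bV)]$ is constant on equivalence classes, then a power of $I(X(\Sigma'))(\bV)$ multiplies $f$ into $R(\bV)$.
\end{lemma}
\begin{proof}
Let $U$ be the complement of $X(\Sigma')$ in the closure of $\tau(\cP^\circ)$. Over $U$, the local sections of Proposition~\ref{prop:structure} take values in $\cP^\circ$. The pullbacks of $f$ along them glue to a regular function $\bar f$ on $U$, and $f=\bar f\circ\tau$ over $U$. Let $h\in I(X(\Sigma'))(\bV)$. For some $N$, the function $h^N\bar f$ agrees with an element $g\in R(\bV)$ wherever $h\ne0$. Then $h^{N+1}f=hg$ on all of $\cP^\circ(\bV)$. The lemma follows, since $I(X(\Sigma'))(\bV)$ is finitely generated.
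\end{proof}

We use the following chain of closed invariant subsets:
\begin{equation}\label{eq:chain}
\Sigma_{-1}\subset\Sigma_0\subset\cdots\subset\Sigma_{r-1}=\Sigma^{1}\subset\Sigma^2\subset\cdots\subset\Sigma^r=\Sigma .
\end{equation}
Here $\Sigma^t$ is the locus where $\cA$ has at most $t$ maximal ideals, i.e., where its trace form has rank at most $t$. On $\Sigma^1$ the algebra is local. Its character is $\chi=\frac1r\operatorname{tr}$, and its maximal ideal is $\fm=\ker\chi$. The subset $\Sigma_c\subset\Sigma^1$ is defined by $\ell(\fm^{c+1})=0$. We have $X(\Sigma_{-1})=Z$ and $X(\Sigma)=X_r$.

\begin{proposition}\label{prop:nonlocal}
Let $(\Sigma',\Sigma'')=(\Sigma^{t-1},\Sigma^t)$ with $t\ge2$. If $k[X(\Sigma')]$ is stably noetherian, then so is $R$.
\end{proposition}
\begin{proof}
On $\cP^\circ$ the algebra has exactly $t$ primitive idempotents $\epsilon_1,\ldots,\epsilon_t$. The scheme of idempotents of a finite flat algebra is separated and \'etale over the base. Here all its fibers have $2^t$ points, so it is finite. Hence the orderings of the $\epsilon_j$ form an $\fS_t$-torsor over $\cP^\circ$.

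On this torsor, define tensors $T_j=\ell(\epsilon_j\cdot a(-))$. They lie in $X_{r-1}$, because $\dim\epsilon_j\cA\le r-1$. They are natural in $\bV$, and unchanged by \eqref{eq:units} and by $\GL_r$. We obtain a map
\[
(k[X_{r-1}]^{\otimes t})^{\fS_t}\longrightarrow k[\cP^\circ].
\]
Its image $B$ consists of functions that are constant on equivalence classes. It contains $R$, since $\tau=\sum_jT_j$. It is stably noetherian by Lemma~\ref{lem:closure}(b), and spread by Lemma~\ref{lem:spread}. By Lemma~\ref{lem:birational}, Theorem~\ref{thm:descent} applies with $Y=X(\Sigma')$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $(\Sigma',\Sigma'')=(\Sigma_{c-1},\Sigma_c)$ with $0\le c\le r-1$. If $k[X(\Sigma')]$ is stably noetherian, then so is $R$.
\end{proposition}
\begin{proof}
On $\cP^\circ$, write $a_i=\xi_i+\eta_i$, where $\xi_i=\chi\circ a_i$ and $\eta_i$ takes values in $\fm$. Define $q_i$ and $u_i$ from $\xi_i$ and $\eta_i$ as for the tangent algebra. For $y_1,\ldots,y_{2c}\in\fm$, put
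\[
\vartheta(y_1,\ldots,y_{2c})=\sum_{I\subset[2c],\ |I|=c}\ell\Bigl(\prod_{j\in I}y_j\Bigr)\,\ell\Bigl(\prod_{j\notin I}y_j\Bigr).
\]
Extend $\vartheta$ to $\cA$ through the projection $\alpha\mapsto\alpha-\chi(\alpha)$. Since $\ell(\fm^{c+1})=0$, the form $\vartheta$ vanishes when one of its arguments lies in $\fm^2$.

By the first fundamental theorem of invariant theory, the elements of $D_{2c,r}^{\GL_r}$ are polynomials in the $q_i$ and in the values of $\vartheta$ on the $u_i$. So they depend on the $u_i$ only modulo $\fm^2$. Modulo $\fm^2$, multiplication in $\cA$ gives exactly the merging rule of the tangent algebra. We therefore obtain a natural map $D_{2c,r}^{\GL_r}\to k[\cP^\circ]$. Let $R'$ be its image, which is stably noetherian and spread. The substitution \eqref{eq:units} multiplies $q_i$ and the class of $u_i$ modulo $\fm^2$ by $\chi(\gamma_i)^2$, and multiplies $\vartheta$ by $\prod_i\chi(\gamma_i)^{-2}$. So the functions in $R'$ are constant on equivalence classes.

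Let $H=R'_2$. It is spanned by the functions
\begin{equation}\label{eq:quadric}
\vartheta\bigl((u_i(v_i\wedge v_i'))_{i\in K}\bigr)\prod_{i\notin K}q_i(v_iv_i'),\qquad K\subset S,\ |K|=2c .
\end{equation}
We claim that $H\subset R$. For $T=\ell\circ a$, evaluate $T\otimes T$ on
\[
\bigotimes_{i\in K}(v_i\otimes v_i'-v_i'\otimes v_i)\otimes\bigotimes_{i\notin K}(v_i\otimes v_i').
\]
The result is the value of $\ell\otimes\ell$ on a product in the local algebra $\cA\otimes\cA$. Let $\mathfrak n$ be the maximal ideal of this algebra, so that $\ell\otimes\ell$ kills $\mathfrak n^{2c+1}$. For $i\in K$, the $i$-th factor of the product is $1\otimes u-u\otimes1$ modulo $\mathfrak n^2$, where $u=u_i(v_i\wedge v_i')$. For $i\notin K$, it is $q_i(v_iv_i')$ modulo $\mathfrak n$. Only the terms with $c$ factors on each side survive, so the result is $(-1)^c$ times \eqref{eq:quadric}. This proves the claim.

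Next we show that $R/(H)$ is $I(X(\Sigma'))$-torsion. Let $T$ be a point of the closure of $\tau(\cP^\circ)$ outside $X(\Sigma')$, and write it as in Proposition~\ref{prop:structure}(a). Then $\ell(\fm^{c+1})=0$ and $\ell(\fm^c)\neq0$. By polarization, $\ell(y^c)\ne0$ for some $y\in\fm$. Thus $\vartheta(y,\ldots,y)=\binom{2c}{c}\ell(y^c)^2\neq0$, so $\vartheta$ is a nonzero form on $\fm/\fm^2$. For each $b$, the vectors $\eta_i(v)=u_i(1_i\wedge v)$ with $i\in L_b$ generate $\cA$, so they span $\fm/\fm^2$. Hence we can choose one such vector for each $b\in[2c]$ so that $\vartheta$ is nonzero on them. As $q_i(1_i1_i)=1$, some function \eqref{eq:quadric} is nonzero at $T$. So $R/(H)$ is supported on $X(\Sigma')$.

By Corollary~\ref{cor:torsion}, the algebra $R/(H)$ is stably noetherian. Let $B\subset k[\cP^\circ]$ be generated by $R$ and $R'$. It is stably noetherian by Lemma~\ref{lem:closure}(d), and spread by Lemma~\ref{lem:spread}. By Lemma~\ref{lem:birational}, Theorem~\ref{thm:descent} applies with $Y=X(\Sigma')$.
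\end{proof}

\subsection{Proof of the noetherianity theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algebra $k[Z]=k[X(\Sigma_{-1})]$ is stably noetherian by Proposition~\ref{prop:degenerate}. Move up the chain \eqref{eq:chain}, using Propositions~\ref{prop:local} and~\ref{prop:nonlocal} together with \eqref{eq:union}. We find that $k[X_r]$ is stably noetherian, which completes the induction on $r$. Finally, $A/\fd_{r+1}$ is $I(X_r)$-torsion. So it is stably noetherian by Corollary~\ref{cor:torsion}, and hence noetherian.
\end{proof}

\section{Syzygies}\label{s:syz}

\begin{theorem}\label{thm:tor}
Let $M$ be a finitely generated graded $A/\fd_{r+1}$-module. For every $p$, the $\Delta$-module $\Tor_p^A(M,k)$ is generated by finitely many elements. In particular, it is supported in finitely many degrees.
\end{theorem}
\begin{proof}
Combine Theorem~\ref{thm:main} and Lemma~\ref{lem:koszul}. The last claim holds because morphisms of families preserve degrees.
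\end{proof}

\begin{corollary}\label{cor:variety}
Let $Y\subset X_r$ be a $\Delta$-variety. For every $p$, there are finitely many minimal $p$-th syzygies, on finitely many families, whose images under morphisms span the minimal $p$-th syzygies of $Y(\bV)$ for every $\bV$.
\end{corollary}
\begin{proof}
Take $M=k[Y]$ in Theorem~\ref{thm:tor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:syz}]
Pullback along a morphism sends pure tensors to pure tensors. Every flattening of a sum of $r$ pure tensors has rank at most $r$. So $\sigma_r$ is a $\Delta$-variety contained in $X_r$, and Corollary~\ref{cor:variety} applies.
\end{proof}

\begin{remark}\label{rmk:trees}
Consider the general Markov model with $r$ states on a tree whose leaves are observed and whose internal vertices are hidden. An internal vertex partitions the leaves, and so determines a merged family $\bV_\pi$. Draisma--Kuttler \cite{dk09} proved that the ideal of the model is the sum of the ideals of the varieties $\sigma_r(\bV_\pi)$ over all internal vertices. Hence it is generated in degrees $\le d(r,1)$, whatever the tree.
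\end{remark}

\end{document}
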